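\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newenvironment{proof}{\noindent{\bf Proof.}\ }{\hfill$\blacksquare$\bigskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Vtop}{V_{\rm top}}

\begin{document}

\title{Logarithmic memory suffices for almost linear cover time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
David and Feige proved that the random walk with the minimum degree local rule covers every connected $n$-vertex graph in $O(n^2)$ expected steps. We show that $O(\log n)$ bits of memory remove this quadratic barrier. For every $\epsilon>0$ there is a walk with that much memory whose cover time on every connected graph with $m$ edges is $O(m^{1+\epsilon})$. The walk moves only along edges, leaves no marks, and sees only the name and degree of the current vertex and the port through which it arrived. The bound is optimal up to the factor $m^\epsilon$, and without vertex names no amount of memory achieves an exponent below~2.

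The transition rule is nonuniform, but it can be made uniform at a small cost in memory. This gives a randomized algorithm for undirected $s$-$t$ connectivity with time $O(m^{1+\epsilon})$ and space $O(\log n\,(\log\log n)^3)$, so that both resources are nearly optimal at once.
\end{abstract}

\section{Introduction}

Let $G$ be a simple connected graph with $n$ vertices and $m$ edges. The vertices have distinct {\em names} in $[n]=\{1,\dots,n\}$, and the edges at a vertex $v$ have distinct {\em port numbers} in $[d(v)]$, where $d(v)$ is the degree of $v$. Names and port numbers are chosen by an adversary. We use the following notions.

\begin{itemize}
\item A {\em walk with $S$ bits of memory} occupies one vertex at a time and has a state in $\{0,1\}^S$. In each step it chooses, possibly at random, a new state and a port through which to leave. The choice depends only on its state, on the name and degree of the current vertex, and on the port through which it entered. The rule may depend on $n$ and $m$, but not otherwise on $G$.

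\item The {\em cover time} of such a walk is the maximum, over starting vertices, of the expected number of steps until every vertex has been visited.
\end{itemize}

The simple random walk has cover time $O(mn)$~\cite{AKLLR}. A bias towards neighbors of low degree improves the worst case: David and Feige~\cite{DF} proved that the conductances $1/\min[d(u),d(v)]$ give cover time $O(n^2)$. On a regular graph, however, every rule of this kind is just the simple random walk, which can take quadratic time even when $m=O(n)$. Depth first search takes $O(m)$ steps, but it remembers which vertices it has seen. The question behind this line of work is how close to the speed of depth first search one can get with very little memory. We show that logarithmic memory gets within a factor of $m^\epsilon$.

\subsection{Related work}

Ikeda, Kubo and Yamashita~\cite{IKY} introduced local rules based on degrees. They obtained cover time $O(n^2\log n)$, and showed that memoryless walks on a path need $\Omega(n^2)$ steps. Nonaka et al.~\cite{NOSY} obtained the same upper bound for Metropolis walks. Abdullah, Cooper and Draief~\cite{ACD} proposed the minimum degree rule and conjectured the bound that was proved in~\cite{DF}.

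The algorithmic form of the question is the time-space tradeoff for undirected $s$-$t$ connectivity, raised by Aleliunas et al.~\cite{AKLLR}. Here the algorithm may also jump between vertices. Following~\cite{BKRU,BF,feige}, Kosowski~\cite{kosowski} obtained time $\tilde O(\max[n^2/S,m])$ in space $S$, where $\tilde O$ hides polylogarithmic factors. To our knowledge this is the best published tradeoff (see~\cite{AJPW,AHKNV} for recent accounts). On sparse graphs it needs almost linear space in order to reach almost linear time. Reingold's algorithm~\cite{reingold} is deterministic and uses logarithmic space, but its running time is a large polynomial.

Lower bounds are known for automata that move pebbles and cannot read vertex names~\cite{BBRRT,edmonds}. In particular, Edmonds~\cite{edmonds} proved that randomized jumping automata need either space $\Omega(\log^2 n/\log\log n)$ or time $n^{1+\Omega(1/\log\log n)}$. Kosowski asked whether the time-space product $\tilde O(n^2)$ is optimal, and a significant improvement was considered unlikely in~\cite{AJPW}.

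Our construction borrows several ideas. Random landmarks come from~\cite{BKRU}, and recursive contraction in small space from~\cite{NSW}. Evaluating a recursively defined graph in place, with a constant number of bits per level, is due to Reingold~\cite{reingold}. We recycle seeds with expanders as in~\cite{INW,RV}, and we merge components by repeatedly sampling edges across cuts as in~\cite{AGM}. Our shortcuts resemble the long range links of~\cite{kleinberg}, and Claim~\ref{claim:explore} is a simple variant of the tethered exploration of Duncan, Kobourov and Kumar~\cite{DKK}.

\subsection{Our results}

\subsubsection{Main results}

All implicit constants in the following two theorems depend on $\epsilon$.

\begin{thm}
\label{thm:walk}
For every $\epsilon>0$ there is a walk with $O(\log n)$ bits of memory whose cover time on every connected graph with $n$ vertices and $m$ edges is $O(m^{1+\epsilon})$.
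\end{thm}

The rule in Theorem~\ref{thm:walk} consults a table of polynomial size that does not depend on the graph. We prove that the table exists by a probabilistic argument. The next theorem needs no table. As in~\cite{kosowski}, we use a random access machine with read-only input, in which degrees, neighbors and the port numbers at both ends of an edge can be found in polylogarithmic time. Sorted adjacency arrays suffice.

\begin{thm}
\label{thm:alg}
For every $\epsilon>0$, undirected $s$-$t$ connectivity has a randomized algorithm with one-sided error that always runs in time $O((n+m)^{1+\epsilon})$ and uses $O(\log n\,(\log\log n)^3)$ bits of space, including all stored random bits.
\end{thm}

The proof builds an implicit hierarchy of clusters, which we call a tower. It has three parts.

\begin{enumerate}
\item For a large constant $k$, every graph of degree four can be clustered so that its large components shrink by a factor of $k^{1-o(1)}$, while navigating a cluster costs little more than $k$ moves (Lemma~\ref{lem:key}). This is where the quadratic barrier is broken.

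\item Given a tower, one can generate a random graph of constant degree on its top clusters that crosses any given cut with probability $1/2$. Its edges can be followed in both directions (Lemma~\ref{lem:sampler}).

\item We sample such graphs, cluster them in turn, and repeat. Every move can be undone, so the walk never stores a vertex name in order to return to it. Each of the $O(\log n)$ levels needs only $O(1)$ bits on average.
\end{enumerate}

The constants that result are very large.

\subsubsection{Additional results}

Two short arguments delimit Theorem~\ref{thm:walk}. Both allow unbounded memory. The first is standard.

\begin{proposition}
\label{pro:linear}
Let $n\ge3$ and $n-1\le m\le \binom{n-1}{2}+1$. Every walk has cover time at least $m/2$ on some connected graph with $n$ vertices and $m$ edges.
\end{proposition}

The second shows that the exponent in~\cite{DF} cannot be improved without reading names.

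\begin{proposition}
\label{pro:names}
For every $\epsilon>0$ and infinitely many $n$, every walk that ignores vertex names has cover time $\Omega(n^{2-\epsilon})$ on some connected $n$-vertex graph whose degrees are bounded in terms of $\epsilon$.
\end{proposition}

\section{Preliminaries}

Logarithms are to base~2, and permutations are composed from right to left. We use the Chernoff bound in the following form: a sum of independent indicators with mean $\mu$ reaches a value $a\ge6\mu$ with probability at most $2^{-a}$.

Both of our constructions rely on an elementary fact about random permutations.

\begin{lemma}
\label{lem:cycle}
Let $\phi$ be a permutation of a finite set $\Omega$, let $S\subseteq A\subseteq\Omega$ and let $z\in\Omega$. Let $\rho$ permute $A$ uniformly at random and fix all other points. The probability that the cycle of $\phi\rho$ through $z$ meets $A$ but misses $S$ is at most $1/(|S|+1)$.
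\end{lemma}

\begin{proof}
The first point $z'$ of $A$ on the orbit of $z$, and whether there is one, do not depend on $\rho$. We may assume that $z'$ exists and is not in $S$. The first return map of $\phi\rho$ to $A$ is $\psi\rho$, where $\psi$ is the first return map of $\phi$. Hence it is uniformly distributed, and so is the first return map to $S\cup\{z'\}$. The cycle misses $S$ exactly when the latter map fixes $z'$.
\end{proof}

We need three standard tools for saving random bits.

\begin{enumerate}
\item[(R1)] {\em Labels.} Fix a finite set $\Lambda$, an integer $Q$ and $\delta>0$. A seed of $O(\log\log n)$ bits can assign labels from $\Lambda$ to all strings of a given length $O(\log n)$, so that the following holds. For every event that can be decided by reading $Q$ labels adaptively, its probability is within $\delta$ of its probability under independent uniform labels.

\item[(R2)] {\em Expanders.} There is an absolute constant $d$ such that for every even $u$ there are maps $e_1,\dots,e_d$ of $\{0,1\}^u$ to itself with the following property. For every set $S$ of density at least $1/2$, at least $9/10$ of the strings $\sigma$ have some $e_i(\sigma)\in S$. The maps are computable in time polynomial in $u$ and space $O(u)$. (Take a fixed power of the expander of~\cite{GG}.)

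\item[(R3)] {\em Pairwise independence.} One can generate $W$ pairwise independent uniform $u$-bit strings from $O(u+\log W)$ bits, using a random affine map with a Toeplitz matrix. By Chebyshev's inequality, they all miss a set of density $\mu$ with probability at most $1/(\mu W)$.
\end{enumerate}

Fact (R1) is a form of almost $Q$-wise independence~\cite{NN}, and here is a construction. Take a field $F$ of characteristic~2. Read a string as a polynomial with coefficients 0 and 1 and evaluate it at a random point of $F$. Apply a random polynomial of degree less than $Q$, and reduce the result, read as an integer, modulo $|\Lambda|$. Any $Q$ fixed strings get labels within total variation distance $O((Q^2\log n+Q|\Lambda|)/|F|)$ of uniform. A decision tree of depth $Q$ has at most $|\Lambda|^Q$ leaves, so $|F|=O(\log n)$ suffices. Labels are computable in polylogarithmic time and logarithmic space. We pad all seeds to even length.

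\subsection{Networks and towers}

A {\em network} $H=(V,f,g)$ is a finite set with two permutations. We view it as a graph of degree four, in which a {\em move} applies one of $f^{\pm1},g^{\pm1}$. A sequence of moves is a word, and it is undone by the inverse word. We write $B(x,R)$ for the ball of radius $R$ around $x$, and $\kappa(H)$ for the number of components.

A {\em tower} over $H$ is a sequence of sets of {\em nodes} $V_0=V,V_1,\dots,\Vtop$. Every node has a {\em class}, which is a component of $H$. The class of a vertex of $H$ is its own component. Each level $j\ge1$ is of one of two kinds.

\begin{itemize}
\item In a {\em merge}, $V_{j-1}$ is partitioned into {\em blocks}, each consisting of nodes of a single class. Every block is ordered, and its first member is its {\em head}. The set $V_j$ consists of the heads, and we identify a block with its head.

\item In a {\em split}, $V_j=V_{j-1}\times\mathbb Z_W$ for some $W$. The second coordinate is called a {\em tag}, and the class is inherited from the first coordinate.
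\end{itemize}

Thus the name of a node consists of a vertex of $H$ and one tag for each split up to its level. The walk stands at a node by standing at that vertex and holding those tags. All names will have $O(\log n)$ bits.

The partitions are never stored. Instead, every merge comes with a {\em navigation procedure}. When called at $x\in V_{j-1}$, it reports the size of the block of $x$ and the position of $x$ in it, and it takes the walk to any requested member of that block. The {\em cost} of a procedure is the maximum number of calls in its call tree, where a move of $H$ counts as one call. Its {\em frame} is the private memory that it keeps while its own calls are executed. We write $c_j$ for the cost of navigation at level $j$.

\section{Proofs of Theorems~\ref{thm:walk} and~\ref{thm:alg}}

\subsection{A tower of constant height}

We start with the key lemma. In its statement and proof, $p$ is fixed and $o(1)$ refers to $\beta\to\infty$, uniformly over all networks.

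\begin{lemma}
\label{lem:key}
Let $\beta$ be a sufficiently large integer and let $k=\beta^p$. For every network $H$, a seed of $O_k(\log\log n)$ bits defines a tower of $p$ merges over $H$. For every seed, all blocks have size at most $L=\beta k^{o(1)}$, and navigation has cost $c_j\le\beta^{j+1}k^{o(1)}$ and a frame of $O_k(1)$ bits. For a random seed,
$$\E|V_p|\le k^{-1+o(1)}|V|+k\,\kappa(H).$$
\end{lemma}

\begin{proof}
Set
$$q=\lceil\sqrt{\log k}\,\rceil,\qquad b=2^q,\qquad J=\lceil\log^2k\rceil,\qquad r_i=Jb^i .$$
Then $b$ and $J$ are $k^{o(1)}$, and $k\le r_q\le k^{1+o(1)}$. Every vertex $v$ gets a label with four independent parts:
\begin{itemize}
\item a {\em rank} in $\{0,\dots,q\}$, with $\Pr[\rank(v)\ge i]=b^{-i}$;
\item a uniform {\em fingerprint} of $2J$ bits;
\item $J$ uniform permutations, used in Step~3;
\item a uniform number $\xi(v)\in[k]$, used in Step~4.
\end{itemize}
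The tower and the bounds on sizes and costs will be valid for every labeling. We compute probabilities for independent labels, and pass to (R1) at the end.
\medskip

\noindent{\bf Step 1: adding shortcuts.}
Breadth first search is too slow for a walk that cannot jump, so we map balls in a different way.

\begin{claim}
\label{claim:explore}
Let $D\ge1$ be an integer. A walk that starts at $x$ and recognizes previously visited vertices can learn all edges incident with $B(x,D)$ in $O(|B(x,3D)|)$ moves, without leaving $B(x,3D)$.
\end{claim}

\begin{proof}
A {\em burst} from a new vertex $v$ is a depth first search through new vertices. It ends when it has visited $D$ of them or is exhausted, and then returns to $v$. If it visited $D$ vertices, its search tree becomes {\em pending}. Otherwise all edges at its vertices have been traversed.

Begin with a burst from $x$. As long as some pending tree is within distance $D$ of $x$ in the map of traversed edges, walk to it and tour it. During the tour, traverse every edge at its vertices and start a burst from every new endpoint. The tree then ceases to be pending, and the walk returns to $x$.

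The walk stays in $B(x,3D)$. A burst costs a constant times its size. Apart from bursts, handling a tree costs $O(D)$ moves, which we charge to its $D$ vertices. Finally, induction on $\dist(x,v)$ shows that at termination every $v\in B(x,D)$ appears in the map at its true distance. Hence it is in no pending tree, and all its edges have been traversed.
\end{proof}

For $0\le i<q$ and each power of two $D\le10r_q$, we define the {\em $(i,D)$-list} of a vertex $x$. It is empty if $\rank(x)<i$. Otherwise run Claim~\ref{claim:explore}, recognizing vertices by their fingerprints. Abort if the map becomes inconsistent, if it has more than $r_{i+1}$ vertices, or if the number of moves exceeds the corresponding bound $O(r_{i+1})$. In all cases, return to $x$ by undoing the moves.

The list contains one word for each vertex $y\ne x$ of rank at least $i$ that is within distance $D$ of $x$ in the map. To choose the word, take the lexicographically first shortest word that leads from the endpoint with smaller fingerprint to the other endpoint, and invert it if necessary so that it starts at $x$. If the search was aborted, or if there are more than $6bJ$ words, the list is empty instead.

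Suppose that a word $w$ in the $(i,D)$-list of $x$ leads in $H$ to $y$, and that $w^{-1}$ is in the $(i,D)$-list of $y$. Then we pair these two list positions and call the pair a {\em shortcut of order $i$}. Since we compare words, this pairing is an involution even when fingerprints collide.

Let $H^+$ be $H$ together with the shortcuts. Each vertex has $\Delta=k^{o(1)}$ ports in $H^+$: four for its moves and one for every possible list position. A position that is not in a shortcut is paired with itself. Following a port of order $i$ at $x$ costs $O(r_{i+1})$ moves if $i\le\rank(x)$, and nothing otherwise. So if we define the {\em weight} of $x$ as $\lambda(x)=b^{\rank(x)}$, every port at $x$ can be followed in $O(bJ\lambda(x))$ moves.
\medskip

\noindent{\bf Step 2: balls in $H^+$ grow quickly.}
Call a pair $(x,y)$ in the same component an {\em $i$-hop} if $\dist(x,y)\le1$ or $|B(x,64\dist(x,y))|\le r_i$. Here distances and balls are those of $H$, so hops do not depend on the labels. Let $Q=256(1+\lceil\log r_q\rceil)$.

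\begin{claim}
\label{claim:hops}
Let $1\le R\le r_q$, and let $Y_i(x,R)$ be the set of vertices in $B(x,2R)$ that can be reached from $x$ by at most $Q$ $i$-hops. Then $Y_i(x,R)$ contains $B(x,R)$ or has more than $r_i$ elements.
\end{claim}

\begin{proof}
Consider any ball $B(z,R')$. A shortest path from $z$ to a vertex of the ball can be cut into at most 256 pieces. The pieces have length~1 if $R'<256$, and length at most $R'/128$ otherwise. A piece that starts at $z'$ is an $i$-hop unless $R'\ge256$ and $|B(z',R'/2)|>r_i$. Hence either the whole ball is reached from $z$ within 256 hops, or $R'\ge256$ and within 256 hops we reach some $z'\in B(z,R')$ with $|B(z',R'/2)|>r_i$.

Start with $B(x,R)$, and as long as the first alternative fails, replace $B(z,R')$ by $B(z',R'/2)$. There are at most $\log R$ replacements, and all the balls lie in $B(x,2R)$. The last ball is contained in $Y_i(x,R)$. It either equals $B(x,R)$ or has more than $r_i$ elements.
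\end{proof}

\begin{claim}
\label{claim:growth}
There is an integer $\omega=k^{o(1)}$ such that the following holds. If the component of $x$ has at least $k$ vertices, then with probability at least $1-1/k$ there are at least $k$ vertices within distance $\omega$ of $x$ in $H^+$.
\end{claim}

\begin{proof}
Let $\omega_0=J$ and $\delta_0=0$, and define
$$\omega_{i+1}=2Q\omega_i+1,\qquad \delta_{i+1}=2r_qQ\delta_i+4e^{-J}.$$
We show by induction that the ends of any given $i$-hop are within distance $\omega_i$ in $H^+$, except with probability $\delta_i$. The ends of a 0-hop are within distance $J$ already in $H$.

Let $(x,y)$ be an $(i+1)$-hop, and assume $R=\dist(x,y)\ge2$. The ball $Z=B(x,64R)$ has at most $r_{i+1}$ vertices, so $R\le r_q$. Put $X=Y_i(x,R)$ and $Y=Y_i(y,R)$, which are subsets of $Z$. Except with probability $2r_qQ\delta_i$, all of $X$ is within distance $Q\omega_i$ of $x$ in $H^+$, and likewise for $Y$ and $y$. This suffices if $X$ and $Y$ intersect.

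If they do not, both have more than $r_i$ elements by Claim~\ref{claim:hops}. Each of the following four events then fails with probability at most $e^{-J}$: the set $X$ contains a vertex $x'$ of rank at least $i$; the set $Y$ contains such a vertex $y'$; the fingerprints in $Z$ are distinct; and $Z$ has at most $6bJ$ vertices of rank at least $i$. Suppose that all four hold, and let $D$ be the power of two in $[5R,10R)$. Then $\dist(x',y')\le D$, and both $B(x',3D)$ and $B(y',3D)$ lie in $Z$. So both searches produce correct maps, and $x'$ and $y'$ list mutually inverse words. They are joined by a shortcut, which completes the induction.

Claim~\ref{claim:hops} with $i=q$ and $R=k$ gives $k$ vertices that are reached from $x$ by at most $Q$ $q$-hops. Take $\omega=Q\omega_q\le QJ(3Q)^q=k^{o(1)}$. The failure probability is at most $kQ\delta_q\le k^{O(q)}e^{-J}\le1/k$.
\end{proof}

\noindent{\bf Step 3: finding long cycles.}
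Let $M=4\omega$. The {\em points} of a vertex $v$ are the triples $(v,e,a)$, where $e\in[\Delta]$ is a port and $a\in[M]$. Its {\em home point} is $(v,1,1)$. Let $\Pi$ be the involution that follows the port $e$ and keeps $a$. For $u\in[J]$, let $\rho_u$ permute the points of each vertex according to the $u$th permutation in its label, and put $\tau_u=\Pi\rho_u$.

Fix $H^+$, and consider the cycle of $\tau_u$ through the home point of $x$. Suppose that port $e$ of $v$ leads to $v'$. If the cycle contains any of the $M$ points $(v,e,a)$, then the preceding point belongs to $v'$. Condition on the permutations at all vertices other than $v$ and apply Lemma~\ref{lem:cycle}. It follows that the cycle visits $v$ but not $v'$ with probability at most $1/(M+1)$. Summing along a path, the cycle misses a given vertex within distance $\omega$ of $x$ with probability at most $1/4$. If there are $k$ such vertices, it visits at least $k/2$ of them with probability at least $1/2$.

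Call $x$ {\em good} if one of the $J$ cycles through its home point visits at least $k/2$ vertices. By Claim~\ref{claim:growth}, if the component of $x$ has at least $k$ vertices then
\begin{equation}
\label{eq:good}
\Pr[x\mbox{ is not good}]\le 1/k+2^{-J}.
\end{equation}

\noindent{\bf Step 4: forming the blocks.}
Define nested sets of landmarks $V=S_0\supseteq S_1\supseteq\dots\supseteq S_p$ by
$$S_j=\{v:\ \xi(v)\le J\lambda(v)\beta^{p-j}\}.$$
Given the other parts of the labels, vertices belong to $S_j$ independently, with probability $\min[1,J\lambda(v)/\beta^j]$. In particular, vertices outside $S_j$ have weight less than $\beta^j$.

Let $x\in S_{j-1}\setminus S_j$. The {\em $u$th route} of $x$ follows $\tau_u$ from the home point of $x$ to the first point of a vertex in $S_j$. The route is {\em admissible} if it exists and its points other than the last satisfy two conditions:
\begin{itemize}
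\item their total weight is at most $2\Delta M\beta^j$, where a point has the weight of its vertex;
\item at most $2\beta J+1$ of them are home points of vertices in $S_{j-1}$.
\end{itemize}
The {\em parent} of $x$ is the last vertex of its admissible route of least index $u$. If there is no admissible route, $x$ is an {\em orphan}. At level $j$, every $y\in S_j$ is the head of a block that consists of $y$ and its children. All other nodes form blocks of size one. Thus $V_j$ consists of $S_j$ and the orphans of levels up to $j$.

For a given $u$, the routes that end at a given point are suffixes of one another, so at most $2\beta J+1$ of them are admissible. Hence blocks have size at most
$$L=1+J\Delta M(2\beta J+1)=\beta k^{o(1)}.$$

We now describe navigation. Following a route until it ends or violates a condition costs $\beta^jk^{o(1)}$ moves, by Step~1. So a node can find its head within that cost. A head $y$ finds its children by following each $\tau_u^{-1}$ from each of its points, until it meets $S_j$ or violates a condition. It skips the points whose port has an order $i$ with $b^i>\beta^j$. Such a port leads to $y$ itself or to another vertex of $S_j$, so no route ends there. Each remaining scan costs $\beta^jk^{o(1)}$ moves.

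These scans find fewer than $L$ admissible routes. For each of them we check, from its first vertex, that no route of smaller index is admissible. In this way every child is found exactly once, and the order of discovery orders the block. A child recognizes its own entry by the index, last point and length of its route. No names are compared. The total cost is $\beta^{j+1}k^{o(1)}$, and a record of all moves made and labels read takes $O_k(1)$ bits.
\medskip

\noindent{\bf The number of heads.}
Fix all parts of the labels except $\xi$. Let $x$ be good and let $1\le j\le p$. Along a cycle that makes $x$ good, list the vertices other than $x$ in order of first appearance, and stop as soon as their total weight reaches $\beta^j/4$. This is possible since $k/2-1\ge\beta^j/4$. The list misses $S_j$ with probability at most $e^{-J/4}$. Without its last vertex, it contains in expectation at most $\beta J/4$ vertices of $S_{j-1}$, and so it contains more than $2\beta J$ of them with probability at most $2^{-2\beta J}$. If neither event occurs and $x\in S_{j-1}\setminus S_j$, then the route along this cycle is admissible, because every vertex has only $\Delta M$ points.

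Together with~(\ref{eq:good}), this shows that a vertex in a component of size at least $k$ is an orphan at level $j$ with probability at most $2/k$. Since $\E\lambda(x)\le q+1$, it belongs to $V_p$ with probability at most $(J(q+1)+2p)/k$. This event is decided by reading $O_k(1)$ labels, so using (R1) changes its probability by at most $1/k$. The smaller components contain at most $k\kappa(H)$ vertices altogether.
\end{proof}

\subsection{Sampling edges at the top of a tower}

Contracting the blocks reduces the number of vertices, but not the number of edges. Nor can we discard edges at random, since a walk cannot tell which of them are bridges. We therefore join edges into trails.

Call $U\subseteq V_j$ a {\em cut} if it contains some but not all of the nodes of some class. A permutation of $V_j\times[31]$ {\em crosses} $U$ if it does not preserve $U\times[31]$. We refer to the second coordinate as the {\em layer}.

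Let a tower have blocks of size at most $L\ge2$, and put $\theta=C L\log L$ for a large absolute constant $C$. Define $P_0=1$ and
\begin{equation}
\label{eq:price}
P_j=\theta(P_{j-1}+c_j)\ \mbox{ at a merge},\qquad P_j=P_{j-1}+1\ \mbox{ at a split}.
\end{equation}
The value at the top level is the {\em price} of the tower.

\begin{lemma}
\label{lem:sampler}
Fix a tower in which every split directly follows a merge. For each level $j$ there are permutations $\pi_{j,\sigma}$ of $V_j\times[31]$, indexed by seeds $\sigma$ of $O_L(j\log\log n)$ bits, with the following properties.
\begin{enumerate}
\item They preserve classes, and they are involutions if level $j$ is a merge.
\item Every cut $U\subseteq V_j$ is crossed by $\pi_{j,\sigma}$ for at least half of the seeds.
\item A procedure with access to $\sigma$, called the {\em sampler}, applies $\pi_{j,\sigma}$ or its inverse at cost at most $P_j$, with a frame of $O_L(1)$ bits.
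\end{enumerate}
\end{lemma}

\begin{proof}
At level 0, use $f$ in layer~1 and $g$ in layer~2, and fix the other layers. This crosses every cut and takes at most one move.

The permutations that we construct at merges will fix layer~31. At a split, apply $\pi_{j-1,\sigma}$ to the first 30 layers of the nodes with tag~0, and fix these layers for other tags. In layer~31, add one to the tag. A cut that separates two copies of a node is always crossed. Every other cut has the form $U'\times\mathbb Z_W$ for a cut $U'$, and induction applies.

It remains to handle a merge. The seed is a pair $(\sigma',h)$, where $\sigma'$ is a seed of level $j-1$ and $h$ is a seed for (R1). Give each block $X$ the {\em inner points} $X\times[31]\times[d]$ and 15 further points, called {\em stops}. So a block has at most $L'=31dL+15$ points. Let $\Pi$ fix the stops, and act as $\pi_{j-1,e_i(\sigma')}$ on the inner points whose last coordinate is $i$. Let $\rho_X$ be a permutation of the points of $X$, read from the label that $h$ assigns to the head of $X$. We arrange that a uniform label gives a uniform permutation. Put $\tau=\Pi\prod_X\rho_X$.

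A {\em trail} is a segment of an orbit of $\tau$ from one stop to the next. It is {\em short} if it has at most $2\ell$ steps, where $\ell=\lceil L'\ln(400L')\rceil$. For every short trail from stop $a$ of $X$ to stop $a'$ of $X'$, let $\pi_{j,\sigma}$ exchange $(X,a)$ and $(X',15+a')$. Let it fix everything else. This is an involution that preserves classes. To evaluate it, follow $\tau$ or $\tau^{-1}$ for at most $2\ell$ steps, and retrace them if no stop is found. This takes $O(\ell)$ calls to navigation at level $j$ and to the sampler at level $j-1$, which proves the first and third properties.

For the second property, color the blocks in $U$ red and the others blue. Call a trail {\em mixed} if its two ends have different colors. The members of the red blocks form a cut of $V_{j-1}$. By induction and (R2), with probability at least $9/10$ the permutation $\Pi$ takes a point $x$ of a red block $X$ to a point $y$ of a blue block $Y$. Fix such $\sigma',x,y$, and let $A$ be the set of points of $X$ and $Y$. Suppose for now that the permutations of the blocks are independent and uniform.

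\begin{claim}
\label{claim:mixed}
With probability at least $7/8$, some mixed trail meets $A$.
\end{claim}

\begin{proof}
Fix the permutations of all other blocks, and write $\tau=\phi\rho_X\rho_Y$. For $a\in A$, follow $\phi(a),\phi^2(a),\dots$ until reaching either $A$ or a stop. If the point reached is in $A$, call it $\psi(a)$. Otherwise call $a$ an {\em exit}, and give it the color of the stop reached. Then $\psi$ is a partial injection with $\psi(x)=y$. Call the points of $A$ outside its image {\em entrances}. Going backwards from an entrance, one meets a stop outside $A$ before meeting $A$. Give the entrance the color of that stop.

Consider the trails that meet $A$, for any choice of $\rho_X,\rho_Y$. Those that start outside $A$ correspond to the entrances, and those that end outside $A$ correspond to the exits. Every stop in $A$ starts one of these trails and ends one. So if the numbers of red exits and red entrances differ, one of the trails is always mixed.

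Otherwise, extend $\psi$ to a permutation of $A$ that takes exits to entrances of the same color. The cycle of $\psi\rho_X\rho_Y$ through $y$ contains a point of $Y$, and also the point $\rho_X^{-1}(x)$ of $X$. Apply Lemma~\ref{lem:cycle} once to $\rho_X$ and once to $\rho_Y$. With probability at least $1-2/16$, the cycle contains a stop of $X$ and a stop of $Y$. Such a cycle describes a cyclic sequence of trails that meet $A$, each of which starts with the color with which the previous one ended. Both colors occur, so one of these trails is mixed.
\end{proof}

Next, expose the forward orbit of a given point one step at a time. Until the orbit closes or reaches a stop, each step chooses uniformly among at most $L'$ unused images, and these include all stops of the current block. So the orbit continues beyond $\ell$ steps with probability at most $e^{-\ell/L'}$. The same holds for the backward orbit. Hence all trails that meet $A$ are short, except with probability $4L'e^{-\ell/L'}\le1/100$.

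Given $\Pi$, the event that a short mixed trail meets $A$ is decided by reading $O_L(1)$ labels. Since $h$ is independent of $\sigma'$, using (R1) costs at most another $1/100$. Thus $U$ is crossed with probability at least $\frac9{10}(\frac78-\frac2{100})>\frac12$.
\end{proof}

A collection of seeds defines a {\em sampled graph} on $\Vtop$, in which $x$ and $y$ are adjacent if one of the corresponding permutations takes some $(x,a)$ to some $(y,a')$. We want this graph to have few components, and we must use few random bits.

\begin{lemma}
\label{lem:components}
Let $s\ge2$ and $\nu\ge1$ be integers. Take $\nu$ independent batches, each of $4s^4$ pairwise independent seeds. The expected number of components of the sampled graph is at most $\kappa(H)+(2/s)^\nu|\Vtop|$.
\end{lemma}

\begin{proof}
Condition on the previous batches, and call their components {\em groups}. A group is {\em unfinished} if it is not a whole class. We claim that, except with probability $1/s$, the next batch puts a given unfinished group $x$ in a component that is a whole class or contains at least $s$ groups. The expected number of unfinished groups is then multiplied by at most $2/s$ in each batch, and the lemma follows.

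Call a pair of groups {\em strong} if a random seed joins them with probability at least $1/(4s^2)$. Let $Z$ be the set of groups connected to $x$ through strong pairs. If $|Z|\ge s$ or $Z$ is a whole class, it suffices that the batch joins all pairs in a fixed tree of fewer than $s$ strong pairs.

Otherwise the union of $Z$ is a cut, so a seed joins $Z$ to some other group with probability at least $1/2$. For any particular group outside $Z$ this probability is less than $1/(4s)$. Greedily form disjoint sets of outside groups, each of which is joined to $Z$ with probability in $[1/(4s),1/(2s))$. After fewer than $s$ sets have been formed, the remaining groups are still joined to $Z$ with probability at least $1/(2s)$. So we obtain $s-|Z|$ such sets. It suffices that the batch joins $Z$ to each of them, and joins all pairs in a spanning tree of strong pairs of $Z$.

In either case we need at most $s$ events, each of probability at least $1/(4s^2)$ per seed. By (R3), the batch misses one of them with probability at most $s\cdot4s^2/(4s^4)=1/s$.
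\end{proof}

\subsection{Stacking towers}

If every application of Lemma~\ref{lem:key} used a new sample from the original network, we would have to store $\Theta(\log n)$ long seeds. We avoid this by doubling the height recursively, so that most samples come from short towers.

Fix an integer $p\ge100$, a constant $\beta_0$ that is sufficiently large in terms of $p$, and an integer $\beta\in[\beta_0,\beta_0^2]$. Let $k=\beta^p$. From now on, implicit constants may depend on $p$ and $\beta_0$.

\begin{lemma}
\label{lem:stack}
Let $T=2^h=O(\log n)$, where $h\ge1$. For every network $H$, a random string of $O(Th^2\log\log n)$ bits defines a tower over $H$ with $O(T)$ levels, whose tags have $O(T)$ bits in total. Its top level is a merge, every split directly follows a merge, its price is at most $k^{(1+3/p)T}$, and
$$\E|\Vtop|\le k^{-(1-20/p)T}|V|+kT\kappa(H).$$
\end{lemma}

\begin{proof}
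We define a random tower ${\cal T}_t(H)$ for $t=1,2,4,\dots,T$. The tower ${\cal T}_1(H)$ is the one in Lemma~\ref{lem:key}. For $t=2^v$ with $0\le v<h$, set
$$\nu_t=p\min[(v+1)^2,h],\qquad s_t=2\lceil k^{3t/\nu_t}\rceil,\qquad W_t=31\cdot4s_t^4\,\nu_t.$$
To construct ${\cal T}_{2t}(H)$, first construct ${\cal T}_t(H)$, and let $V'$ be its top level. Draw seeds $\sigma_i$ for its top sampler as in Lemma~\ref{lem:components}, with parameters $s_t$ and $\nu_t$. Add the split $V'\times\mathbb Z_{W_t}$, and identify the tags with pairs $(a,i)$ of a layer and the index of a seed. Define a network $H'$ on this set as follows. Its first permutation adds one to the tag. Its second takes $(x,a,i)$ to $(\pi_{\sigma_i}(x,a),i)$. Finally, continue with an independent copy of ${\cal T}_t(H')$.

The components of $H'$ correspond to those of the sampled graph. Each lies in one class of $H$, so the result is a tower over $H$. Moreover, given ${\cal T}_t(H)$,
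\begin{equation}
\label{eq:kappa}
\E\,\kappa(H')\le\kappa(H)+k^{-3t}|V'|.
\end{equation}

\noindent{\bf Tags.}
We have $\log(2W_t)\le(12t/\nu_t)\log k+\log\nu_t+16$ and $\sum_t1/\nu_t\le3/p$. Also, $\sum_t(\log\nu_t+16)/(2t)$ is bounded in terms of $p$ alone. Hence for large $\beta_0$,
\begin{equation}
\label{eq:tags}
\sum_{t=1,2,4,\dots,T/2}\frac{\log(2W_t)}{2t}\le\frac{19}{p}\log k.
\end{equation}
The final tower has $T/(2t)$ splits with parameter $W_t$, so its tags have $O(T)$ bits. It has $pT$ merges and $T-1$ splits.
\medskip

\noindent{\bf Size.}
Put $a_1=k^{-1+1/p}$ and $a_{2t}=2W_ta_t^2$. By~(\ref{eq:tags}),
$$k^{-t}\le a_t\le k^{-(1-20/p)t}\qquad\mbox{and}\qquad 2W_t\le k^{38t/p},$$
and so $2W_ta_t\le1$. We claim that the top of ${\cal T}_t(H)$ has expected size at most $a_t|V|+kt\kappa(H)$. For $t=1$ this is Lemma~\ref{lem:key}. For $2t$, apply the induction hypothesis to $H'$, and use~(\ref{eq:kappa}) and $kt\cdot k^{-3t}\le a_t$. The expected size is at most
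\begin{align*}
a_tW_t\,\E|V'|+kt\left(\kappa(H)+k^{-3t}\E|V'|\right)
&\le2W_ta_t\,\E|V'|+kt\kappa(H)\\
&\le a_{2t}|V|+2kt\kappa(H).
\end{align*}

\noindent{\bf Price.}
Let $P(t)$ be the maximum price of ${\cal T}_t$. By~(\ref{eq:price}) and Lemma~\ref{lem:key}, we have $P(1)\le\beta^{p+2}k^{o(1)}$, and so $P(1)+1\le k^{1+3/p}$. In ${\cal T}_{2t}(H)$, both the cost of a move of $H'$ and the value of~(\ref{eq:price}) at the middle split are at most $P(t)+1$. Since the recurrence is linear, $P(2t)\le(P(t)+1)P(t)$. Thus $P(2t)+1\le(P(t)+1)^2$, which gives the stated price.
\medskip

\noindent{\bf Random bits.}
The $T$ applications of Lemma~\ref{lem:key} use $O(T\log\log n)$ bits. By (R3), a split with parameter $W_t$ uses $O(\nu_tt\log\log n)$ bits. There are $T/(2t)$ such splits, $\nu_t\le ph$, and $t$ takes $h$ values.
\end{proof}

\subsection{The walk}

We now prove Theorems~\ref{thm:walk} and~\ref{thm:alg}.
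\medskip

\begin{proof}
Let $V$ be the set of pairs $(v,i)$, where $v$ is in the component of the starting vertex and $i$ is a port of $v$. (An isolated starting vertex is trivial to handle.) Let $f$ advance $i$ cyclically. Let $g$ traverse the edge at port $i$ and return its other endpoint together with the port of arrival. Then $H=(V,f,g)$ is a connected network with at most $N=2(n+m)$ vertices, and a move of $H$ takes at most one step in $G$. We may assume that $N$ is large.

Let $T$ be the largest power of two with $\beta_0^{(p-20)T}\le N$, and let $\beta$ be the least integer with $\beta^{(p-20)T}\ge N$. Then $T=O(\log n)$ and $\beta_0\le\beta\le\beta_0^2$. Since $\beta\le(\beta-1)^{1+1/p}$, we also have $k^T\le N^{(p+1)/(p-20)}$. The tower of Lemma~\ref{lem:stack} therefore satisfies $\E|\Vtop|\le1+kT$, and its price is
$$P\le N^{(1+3/p)(p+1)/(p-20)}\le N^{1+\epsilon/2}$$
if $p$ is large enough. Put $z=10(1+kT)=O(\log n)$. A {\em run} does the following.

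\begin{enumerate}
\item Draw the random string of the tower. Climb to $\Vtop$, by moving to the head at each merge and choosing tag~0 at each split.

\item Repeat the following $620z^4+1$ times. Visit all descendants of the current top node $x$ and return to $x$. Then draw a new seed $\sigma$ and a uniform layer $a$, and move to the node of $\pi_\sigma(x,a)$.
\end{enumerate}

Descendants are visited recursively: at a merge we go through the members of the block, and at a split we ignore the tag. By~(\ref{eq:price}), this costs at most $P$, and so do the climb and each call of the sampler. Hence a run always costs $O(z^4P)$.
\medskip

\noindent{\bf A run covers the component with probability at least $4/5$.}
With probability at least $9/10$ we have $|\Vtop|\le z$. Fix such a tower. The top nodes that are visited form a Markov chain, which is symmetric because each $\pi_\sigma$ is an involution. By Lemma~\ref{lem:sampler}, the transition probabilities across any cut sum to at least $1/62$. So there is a spanning tree whose edges all have transition probability at least $1/(62z^2)$. The commute time across such an edge is at most $62z^3$~\cite{CRRST}. By the spanning tree argument of~\cite{AKLLR}, the cover time of the chain is at most $62z^4$. Thus the run visits all top nodes with probability at least $9/10$. Every vertex of $H$ is a descendant of one of them.
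\medskip

\noindent{\bf Memory.}
There are three kinds of procedures. A sampler calls navigation at its own level and the sampler one level below, except at the bottom of its tower, where it is just a move. Navigation calls moves of a network at a lower level. A move of a network $H'$ calls a sampler one level below. Hence the call stack contains at most two frames per level. Each has $O(1)$ bits, and it determines which procedure runs in the next frame. The tags are kept once, in a shared register, and no procedure alters a tag above its own level. So the stack, the tags, the current port and the loop counter take $O(\log n)$ bits.

Seeds are not kept in frames. The seed of a navigation procedure is a fixed part of the random string of the tower. An active sampler belongs to a chain of sampler calls, which was started either by the main loop or by a move of some $H'$. The first seed of the chain is the current $\sigma$ in the former case, and it is determined by the tag of $H'$ and the random string in the latter. The later seeds are obtained by applying the maps $e_i$, whose indices are in the frames. Whenever a label is needed, we recompute its seed in this way. This takes polylogarithmic time and $O(\log n\log\log n)$ bits of scratch space, which are released before the next call.
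\medskip

\noindent{\bf Theorem~\ref{thm:alg}.}
Perform one run from $s$, and accept if it visits $t$. Each call involves polylogarithmic work of its own, so the time is $O(N^{1+\epsilon})$. The space is dominated by the random string of the tower. It has $O(\log n\,(\log\log n)^3)$ bits, since $h=O(\log\log n)$.
\medskip

\noindent{\bf Theorem~\ref{thm:walk}.}
Here $G$ is connected, so $N=O(m)$. We use the argument of Newman~\cite{newman}. There are $2^{O(m\log n)}$ choices of a graph, its port numbers and a starting pair $(v,i)$. Draw $O(m\log n)$ independent strings, each containing all the random bits of a run. By Hoeffding's inequality and a union bound, there is an outcome for which, on every input, at least $2/3$ of the strings give a run that covers the graph. Make this table of strings part of the transition rule.

The walk chooses a random index into the table, performs the corresponding run, and repeats. Its state consists of the index and the $O(\log n)$ bits listed above. Everything that happens between two steps in $G$ is a function of this state, of what the walk sees at the current vertex, and of any new index that it draws. The expected number of runs until $G$ is covered is at most $3/2$, and each run takes $O(m^{1+\epsilon})$ steps.
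\end{proof}

\section{Optimality of Theorem~\ref{thm:walk}}

\subsection{Proof of Proposition~\ref{pro:linear}}

\begin{proof}
Take a connected graph $G_0$ with $n-1$ vertices and $m-1$ edges. Subdivide a uniformly random edge by a vertex named $n$, keeping the port numbers of $G_0$. Until it enters that edge, a walk from vertex~1 behaves exactly as it would on $G_0$. The expected position of a random edge in the order of first traversals is at least $m/2$.
\end{proof}

\subsection{Walks that ignore names}

We prove Proposition~\ref{pro:names} by iterating random double covers. Double covers were used for traversal lower bounds in~\cite{BRT,BBRRT,edmonds}, and the graphs below are modeled on the Schreier graphs of Grigorchuk's groups~\cite{grigorchuk}.
\medskip

\begin{proof}
Choose $r$ such that $2^{r-1}/(2^r-1)\le2^{\epsilon-1}$. We construct sets $Y_i$ with permutations $a,b_1,\dots,b_r$. Each $Y_i$ has two {\em ends} $x_i,y_i$, which are fixed by all the $b_j$. The set $Y_0$ consists of its two ends, and $a$ exchanges them. Given $Y_i$, choose a uniform nonzero $\alpha_i\in\{0,1\}^r$ and put $Y_{i+1}=Y_i\times\{0,1\}$. The permutations act on the first coordinate. In addition, $b_j$ flips the second coordinate when the first is $y_i$ and $\alpha_i(j)=1$. The new ends are $x_{i+1}=(x_i,0)$ and $y_{i+1}=(x_i,1)$.

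Join every element of $Y_h$ to its image under each permutation by a path of length three. Number the ports according to the permutation and the direction. This gives a simple connected graph of degree at most $2r+2$, with $n=\Theta(2^h)$ vertices. A walk from $x_h$ that ignores names sees nothing that depends on the $\alpha_i$. So once its coins are fixed, its first $K$ steps trace a fixed word of length at most $K$ in the permutations and their inverses.

Let $X_i$ be the number of passages from one end to the other when this word is read in $Y_i$ from $x_i$. A passage in $Y_{i+1}$ projects to an excursion from $x_i$ back to $x_i$ that visits $y_i$. There are at most $X_i/2$ such excursions. One of them lifts to a passage exactly when $\alpha_i$ has odd inner product with the vector that counts its uses of each $b_j^{\pm1}$ at $y_i$. That vector does not depend on $\alpha_i$, so this has probability at most $2^{\epsilon-1}$. Therefore $\E X_h\le K2^{-(2-\epsilon)h}$. If $K\le\frac12 2^{(2-\epsilon)h}$, then $y_h$ is still unvisited with probability at least $1/2$. Averaging over the $\alpha_i$ gives the required graph.
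\end{proof}

We do not know whether the factor $(\log\log n)^3$ can be removed from Theorem~\ref{thm:alg}, or whether $m^\epsilon$ can be replaced by a polylogarithmic factor in either theorem.

\begin{thebibliography}{99}

\bibitem{ACD} M. Abdullah, C. Cooper and M. Draief. Speeding up cover time of sparse graphs using local knowledge. {\em IWOCA}, 2015.

\bibitem{AGM} K. J. Ahn, S. Guha and A. McGregor. Analyzing graph structure via linear measurements. {\em SODA}, 2012.

\bibitem{AKLLR} R. Aleliunas, R. M. Karp, R. J. Lipton, L. Lov\'asz and C. Rackoff. Random walks, universal traversal sequences, and the complexity of maze problems. {\em FOCS}, 1979.

\bibitem{AJPW} S. Apers, S. Jeffery, G. Pass and M. Walter. (No) quantum space-time tradeoff for USTCON. arXiv:2212.00094, 2022.

\bibitem{AHKNV} B. Aryanfard, M. Henzinger, J. Kuszmaul, J. Nogler and V. Vassilevska Williams. Connectivity in a new bounded-space dynamic model. arXiv:2611.08351, 2026.

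\bibitem{BF} G. Barnes and U. Feige. Short random walks on graphs. {\em SIAM J. Discrete Math.} 9, 1996.

\bibitem{BBRRT} P. Beame, A. Borodin, P. Raghavan, W. L. Ruzzo and M. Tompa. Time-space tradeoffs for undirected graph traversal by graph automata. {\em Information and Computation} 130, 1996.

\bibitem{BRT} A. Borodin, W. L. Ruzzo and M. Tompa. Lower bounds on the length of universal traversal sequences. {\em J. Comput. System Sci.} 45, 1992.

\bibitem{BKRU} A. Z. Broder, A. R. Karlin, P. Raghavan and E. Upfal. Trading space for time in undirected $s$-$t$ connectivity. {\em SIAM J. Comput.} 23, 1994.

\bibitem{CRRST} A. K. Chandra, P. Raghavan, W. L. Ruzzo, R. Smolensky and P. Tiwari. The electrical resistance of a graph captures its commute and cover times. {\em Computational Complexity} 6, 1996.

\bibitem{DF} R. David and U. Feige. Random walks with the minimum degree local rule have $O(n^2)$ cover time. arXiv:1604.08326, 2016.

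\bibitem{DKK} C. A. Duncan, S. G. Kobourov and V. S. A. Kumar. Optimal constrained graph exploration. {\em ACM Trans. Algorithms} 2, 2006.

\bibitem{edmonds} J. Edmonds. Time-space trade-offs for undirected $st$-connectivity on a JAG. {\em STOC}, 1993.

\bibitem{feige} U. Feige. A spectrum of time-space trade-offs for undirected $s$-$t$ connectivity. {\em J. Comput. System Sci.} 54, 1997.

\bibitem{GG} O. Gabber and Z. Galil. Explicit constructions of linear-sized superconcentrators. {\em J. Comput. System Sci.} 22, 1981.

\bibitem{grigorchuk} R. I. Grigorchuk. Degrees of growth of finitely generated groups and the theory of invariant means. {\em Izv. Akad. Nauk SSSR Ser. Mat.} 48, 1984.

\bibitem{IKY} S. Ikeda, I. Kubo and M. Yamashita. The hitting and cover times of random walks on finite graphs using local degree information. {\em Theoret. Comput. Sci.} 410, 2009.

\bibitem{INW} R. Impagliazzo, N. Nisan and A. Wigderson. Pseudorandomness for network algorithms. {\em STOC}, 1994.

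\bibitem{kleinberg} J. Kleinberg. Small-world phenomena and the dynamics of information. {\em NIPS}, 2001.

\bibitem{kosowski} A. Kosowski. Faster walks in graphs: a $\tilde O(n^2)$ time-space trade-off for undirected $s$-$t$ connectivity. {\em SODA}, 2013. arXiv:1204.1136.

\bibitem{NN} J. Naor and M. Naor. Small-bias probability spaces: efficient constructions and applications. {\em SIAM J. Comput.} 22, 1993.

\bibitem{newman} I. Newman. Private vs. common random bits in communication complexity. {\em Inform. Process. Lett.} 39, 1991.

\bibitem{NSW} N. Nisan, E. Szemer\'edi and A. Wigderson. Undirected connectivity in $O(\log^{1.5}n)$ space. {\em FOCS}, 1992.

\bibitem{NOSY} Y. Nonaka, H. Ono, K. Sadakane and M. Yamashita. The hitting and cover times of Metropolis walks. {\em Theoret. Comput. Sci.} 411, 2010.

\bibitem{reingold} O. Reingold. Undirected connectivity in log-space. {\em J. ACM} 55, 2008.

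\bibitem{RV} E. Rozenman and S. Vadhan. Derandomized squaring of graphs. {\em RANDOM}, 2005.

\end{thebibliography}

\end{document}
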